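\documentclass[leqno,a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}
\newcommand{\eps}{\varepsilon}

\title{Brakke's regularity theorem for\\ anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Brakke's local regularity theorem for integral varifolds of codimension one moving by the mean curvature flow of an arbitrary smooth uniformly convex norm, and we deduce that a unit density flow is smooth almost everywhere at almost every time. The monotonicity formula, which is unavailable in this setting, is replaced by an Alexandrov--Bakelman--Pucci estimate for the contact sets of the support together with a Lusin (N) condition.
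\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 53E10, 49Q15, 35D40, 35K93.}
\paragraph{\small Keywords.}{\small Brakke flow, anisotropic mean curvature, partial regularity, contact set.}

\section{Introduction}

Let $n\ge2$ and let $\phi$ be a norm on $\R^{n+1}$ which is smooth away from the origin and uniformly convex, that is, $D^2\phi(\nu)$ is positive definite on $\nu^\perp$ for $\nu\neq0$. A hypersurface with unit normal $\nu$ has energy $\int\phi(\nu)\,d\Haus n$. Anisotropic mean curvature flow is the gradient flow of this energy in the geometry defined by $\phi$, see \cite{BP}. Its normal velocity is $\phi(\nu)H$, where $H=-\Div\nabla\phi(\nu)$. To continue the flow through singularities one passes to varifolds, as Brakke \cite{Br} did for the area. If $V$ is an integral $n$ dimensional varifold with unit normal $\nu$, we put $p=\nu/\phi(\nu)$ and $\xi=\nabla\phi(\nu)$. The first variation of the energy is
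\[
\delta_\phi V(g)=\int\big(\Div g-p\bullet Dg(\xi)\big)\,\phi(\nu)\,d\|V\|.
\]
Let $U\subseteq\R^{n+1}$ be open and let $J$ be an interval not containing its infimum. A family $(\mu_t)_{t\in J}$ of Radon measures over $U$ is a \emph{$\phi$-Brakke flow in $U\times J$} if the following three conditions hold.
\begin{enumerate}
\item For a.e.\ $t$ there are an integral $n$ dimensional varifold $V_t$ and a function $H(\cdot,t)$ with $\mu_t=\phi(\nu)\|V_t\|$ and $\delta_\phi V_t(g)=-\int H\,p\bullet g\,d\mu_t$ for $g\in C^1_c(U,\R^{n+1})$.
\item $\sup_{t\in I}\mu_t(K)+\int_I\int_KH^2\,d\mu_t\,dt<\infty$ for compact $K\subseteq U$ and $I\subseteq J$.
\item For $t_1<t_2$ in $J$ and $0\le\varphi\in C^1_c(U\times J)$,
\begin{equation}\label{brakke}
\int\varphi\,d\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi-\varphi H^2+H\,\xi\bullet\nabla\varphi\big)\,d\mu_t\,dt .
\end{equation}
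\end{enumerate}
Smooth solutions satisfy \eqref{brakke} with equality. We write $\mu=\mu_t\,dt$ and call $M=\spt\mu\subseteq U\times J$ the \emph{support} of the flow.

For the Euclidean norm these are the integral Brakke flows. The basic result about them is Brakke's regularity theorem \cite{Br}: a flow that is close to a plane of multiplicity one is smooth. Complete proofs were given by Kasai and Tonegawa \cite{KT,To}, and by White \cite{Wh} for limits of smooth flows. Regularity up to the final time is due to Stuvard and Tonegawa \cite{ST}, and De Philippis, Gasparetto and Schulze \cite{DGS} found a proof by viscosity methods. These modern proofs all use Huisken's monotonicity formula \cite{Hu}. For a general norm no such formula is known, and already its stationary counterpart characterizes the area, see \cite{Al74}.

In the time independent case this obstacle has recently been overcome. Allard \cite{Al86} proved an anisotropic regularity theorem conditional on a lower density bound. Kolasi\'nski and Santilli \cite{KS1} verified its hypotheses at almost every point of density one, under an absolute continuity assumption on the support. The density bound itself now follows from the anisotropic Michael--Simon inequality \cite{DP,FT,DGPR}, and De Rosa, Firester and Tsiamis \cite{DFT} have obtained a regularity theorem in higher codimension. For the flow, elliptic regularization is developed in \cite{ADMS}. However, \emph{we know of no regularity theorem for varifold solutions of the flow unless $\phi$ comes from an inner product.}

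We prove such a theorem for every $\phi$ as above. Let $B_r(x)$ be the open ball, let $Q_r(x,t)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0,0)$, and let $\omega_n$ be the volume of the unit ball of $\R^n$.

\begin{Theorem}\label{main}
For $0<\delta<1$ there exist $\eps,\rho>0$, depending only on $n$, $\phi$ and $\delta$, with the following property. Suppose $(\mu_t)$ is a $\phi$-Brakke flow in $Q_1$, $e$ is a unit vector, and
\[
(0,0)\in M,\qquad \mu(Q_1)\le(2-\delta)\,\phi(e)\,\omega_n,\qquad\int_{Q_1}(x\bullet e)^2\,d\mu\le\eps .
\]
Then $M$ coincides in $Q_\rho$ with the graph of a smooth function $u$ defined on $(e^\perp\cap B_\rho)\times(-\rho^2,0]$. This graph moves with normal velocity $\phi(\nu)H$ and has multiplicity one for $-\rho^2<t<0$. Each derivative of $u$ is bounded in terms of its order, $n$, $\phi$ and $\delta$.
\end{Theorem}

Two nearby parallel planes show that the number $2$ is optimal. Call a point of $M$ \emph{regular} if, in a space-time neighbourhood of it, the flow is a smooth embedded solution of multiplicity one.

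\begin{Theorem}\label{partial}
Suppose $(\mu_t)$ is a $\phi$-Brakke flow in $U\times J$ and $J$ is open. Then, for a.e.\ $t$ and $\Haus n$ a.e.\ $x$ with $(x,t)\in M$, either $(x,t)$ is regular or $\Theta^n(\|V_t\|,x)\ge2$. In particular, if almost every $V_t$ has density one $\|V_t\|$ almost everywhere, then at almost every time the singular set has $\Haus n$ measure zero.
\end{Theorem}

Our method is the one that Santilli \cite{Sa}, building on Trudinger \cite{Tr}, used to prove second order rectifiability. The support is regarded as a bare closed set and is touched from outside. The maximum principle bounds the trace of the curvature at the contact points. The inequality between the arithmetic and geometric means turns this into an Alexandrov--Bakelman--Pucci (ABP) estimate, that is, a lower bound for the measure of the contact set. A Lusin (N) condition and a density argument complete the proof. We use these steps to \emph{count sheets}, and the form of the Lusin condition that we need is the following.

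\begin{Definition}\label{lusin}
Let $\pi:\R^n\times\R\times\R\to\R^n\times\R$ be given by $\pi(y,t,z)=(y,t)$. A set $A$ and a Borel measure $m$ satisfy the \emph{Lusin (N) condition with unit density} if
\[
\Leb{n+1}(\pi(\Gamma))\le m(\Gamma)\qquad\text{for every $\sigma$-compact $\Gamma\subseteq A$.}
\]
\end{Definition}

Consider a sequence of flatter and flatter flows, stretched in the vertical direction. The upper envelope of the limiting support is a subsolution of a heat equation, and the lower envelope is a supersolution. We touch the supports by steep paraboloids from above and from below. The Main Lemma \ref{abp} is an ABP estimate whose constant tends to \emph{one}, so each of the two contact sets projects onto almost the whole base. By the Lusin condition, each carries the mass of a full sheet. If the envelopes differ on a set of positive measure, the multiplicity near a density point of that set is therefore at least two, which the mass bound forbids. Hence the limit is a single caloric graph (Theorem \ref{criterion}), and flatness improves. The mass bound is recovered at the next scale by integrality.

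Several other ideas are borrowed. The parabolic ABP estimate goes back to Krylov \cite{Kr} and Tso \cite{Ts}, and its use for improving flatness to Savin \cite{Sv} and Wang \cite{Wa}. The iteration on the support follows \cite{DGS}, where a second sheet is excluded by the monotonicity formula. The method of \cite{Sa} was first applied to anisotropic integrands in \cite{KS1}. Lemma \ref{density} is Brakke's clearing out lemma, proved by De Giorgi's iteration. The test function in Lemma \ref{barrier} is modelled on \cite{Il,AS}, and the passage from \ref{main} to \ref{partial} on \cite{KT}.

Two features of our definition of flow should be noted. First, the mobility is the natural one, $\phi(\nu)$. This matters in Lemma \ref{barrier}, and we do not treat other mobilities. Second, condition 1 requires the mean curvature vector to be normal. For the area this is automatic by \cite[5.8]{Br}; see \cite{KS2} for an anisotropic result of this kind.

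\section{Notation and preliminary results}

Inner products of vectors and of matrices are denoted by $\bullet$. In this section $c$ and $C$ are positive constants depending only on $n$ and $\phi$. Besides $\mu$ we use the comparable measure $m=\|V_t\|\,dt$. The class of $\phi$-Brakke flows is invariant under translations and parabolic dilations. For a.e.\ $t$ we have $\spt\mu_t\times\{t\}\subseteq M$.

\subsection{Varifolds with anisotropic first variation}

We quote two results.

\begin{Theorem}[Michael--Simon inequality; \cite{FT}, see also {\cite[Theorem 1.6]{DGPR}}]\label{MS}
Every compactly supported integral $n$ dimensional varifold $V$ in $\R^{n+1}$ satisfies
$\|V\|(\R^{n+1})^{(n-1)/n}\le C\,\|\delta_\phi V\|(\R^{n+1})$.
\end{Theorem}

\begin{Theorem}[Integrality; \cite{Al86}, see also \cite{DR}]\label{integrality}
Suppose integral $n$ dimensional varifolds $V_j$ in a ball have locally uniformly bounded $\|\delta_\phi V_j\|$ and converge to $\theta$ times a hyperplane through its centre. Then the constant $\theta$ is an integer.
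\end{Theorem}

For nonzero vectors $\nu,\nu'$ we put
\[
\alpha=\frac{\nabla\phi(\nu)\bullet\nu'}{\phi(\nu')},\qquad
\beta=\frac{\nabla\phi(\nu')\bullet\nu}{\phi(\nu)},\qquad
T(\nu,\nu')=1-\alpha\beta .
\]
Convexity gives $|\alpha|\le1$ and $|\beta|\le1$, whence
\begin{equation}\label{tilt}
(\alpha-\beta)^2\le2\,T(\nu,\nu').
\end{equation}
By strict convexity, $T(\nu,\nu')=0$ if and only if $\nu$ and $\nu'$ are parallel. If $e$ is a unit vector and $0\le\zeta\in C^1_c(U)$, then the field $g=\zeta\,(x\bullet e)\nabla\phi(e)$ in condition 1 gives
\begin{equation}\label{cacc}
\int\zeta\,T(\nu,e)\,d\mu_t\le C\int|x\bullet e|\,\big(\zeta|H|+|\nabla\zeta|\big)\,d\mu_t .
\end{equation}

\subsection{Two facts from parabolic theory}\label{facts}

Suppose $v(y,t)$ is finite on a cylinder, convex in $y$ and nonincreasing in $t$. Then by \cite[Appendix 2]{Kr}, at almost every $(y,t)$,
\begin{equation}\label{krylov}
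v(y+h,t+s)=v+Dv\bullet h+\tfrac12D^2v\,h\bullet h+v_t\,s+o(|h|^2+|s|).
\end{equation}

A bounded upper semicontinuous viscosity subsolution of the heat equation obeys comparison with solutions, so it is a subtemperature. Subtemperatures satisfy the mean value inequality over heat balls and the strong maximum principle, and bounded decreasing limits of subtemperatures are subtemperatures. A continuous function with the mean value property is a smooth solution. See \cite{Wt}. Recall that a heat ball lies in the past of its centre.

\subsection{The support of a flow}

Let $(\mu_t)$ be a $\phi$-Brakke flow in $U\times J$. Testing \eqref{brakke} with the square of a cutoff function and using Young's inequality, we obtain for $0<r<R$ with $Q_R\subseteq U\times J$
\begin{equation}\label{energy}
\sup_{-r^2<t\le0}\mu_t(B_r)+\int_{Q_r}H^2\,d\mu\le C(R-r)^{-2}\mu(Q_R).
\end{equation}

\begin{Lemma}\label{density}
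If $X\in M$ and $Q_r(X)\subseteq U\times J$, then $\mu(Q_r(X))\ge c\,r^{n+2}$.
\end{Lemma}

\begin{proof}
We first find $c_0>0$ such that $\mu(Q_1)\le c_0$ implies $\mu(Q_{1/2})=0$. For a.e.\ $t$ and a.e.\ $s<1$, the total first variation of $V_t$ restricted to $B_s$ is at most $C\int_{B_s}|H|\,d\mu_t+C\frac{d}{ds}\mu_t(B_s)$. Applying \ref{MS} and averaging over $s\in(r,R)$, we get
\[
\mu_t(B_r)\le C\mu_t(B_R)^{1/n}\int_{B_R}\big(|H|+(R-r)^{-1}\big)\,d\mu_t .
\]
Let $r_j=2^{-1}+2^{-j-1}$ and $E_j=\mu(Q_{r_j})$. Integrate the last inequality in time with $r=r_{j+2}$ and $R=r_{j+1}$. By \eqref{energy} and the Cauchy--Schwarz inequality,
\[
E_{j+2}\le C(4^jE_j)^{1/n}\,2^jE_j\le C\,8^jE_j^{1+1/n}.
\]
Hence $E_{2j}\to0$ if $E_0$ is small, which gives $c_0$.

Now suppose $X=(x,t)$ and $\mu(Q_r(X))<c_0(r/2)^{n+2}$. Take $t'>t$ close to $t$, or $t'=t$ if $t=\max J$. Then $\mu(Q_{r/2}(x,t'))\le c_0(r/2)^{n+2}$. So $\mu$ vanishes on $Q_{r/4}(x,t')$, which is a neighbourhood of $X$ in $U\times J$, and $X\notin M$.
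\end{proof}

In particular, if the flow is restricted to times $t\le t_0$, its support becomes $M\cap\{t\le t_0\}$.

Given a unit vector $e$, we write $x=y+ze$ with $y\in e^\perp\simeq\R^n$, and we regard $M$ as a set of points $(y,t,z)$.

\begin{Lemma}\label{lusinflow}
For every $e$, the pair $M$, $m$ satisfies the Lusin (N) condition with unit density.
\end{Lemma}

\begin{proof}
The Borel set $Z=M\cap\{(x,t):\Theta^{*n}(\mu_t,x)=0\}$ has $\mu(Z)=0$. Let $O\supseteq Z$ be open in $U\times J$. By the $5r$ covering lemma for the parabolic metric, there are disjoint cylinders $Q_{r_i}(X_i)\subseteq O$ with $X_i\in Z$ such that the parabolic balls of centre $X_i$ and radius $5r_i$ cover $Z$. By \ref{density},
\[
\Leb{n+1}(\pi(Z))\le C\sum r_i^{n+2}\le C\mu(O).
\]
Thus $\pi(Z)$ is a null set. Let $\Gamma\subseteq M$ be $\sigma$-compact, and let a subscript $t$ denote a time slice. For a.e.\ $t$, since $V_t$ is integral,
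\[
\Leb n(\pi(\Gamma)_t)\le\Haus n(\Gamma_t\setminus Z_t)\le\|V_t\|(\Gamma_t).
\]
Integration in $t$ completes the proof.
\end{proof}

\begin{Lemma}\label{barrier}
Suppose $X_0=(x_0,t_0)\in M$, $f$ is smooth near $X_0$, $\nabla f(X_0)\ne0$, and the restriction of $f$ to $M\cap\{t\le t_0\}$ has a local maximum at $X_0$. Then
\[
\partial_tf\ge\phi(\nabla f)\,D^2\phi(\nabla f)\bullet D^2f\qquad\text{at $X_0$.}
\]
\end{Lemma}

\begin{proof}
Suppose not. Subtracting $f(X_0)+|x-x_0|^4+(t-t_0)^2$, we may assume that the maximum is strict and equals $0$. Put
\[
\lambda=\phi(\nabla f),\qquad Y=\lambda\nabla\phi(\nabla f),\qquad G(x,t,\nu)=\Div Y-p\bullet DY(\xi).
\]
If $\nu$ is parallel to $\nabla f$, the identities $p\bullet\xi=1$ and $D^2\phi(\nabla f)\nabla f=0$ give $G=\lambda D^2\phi(\nabla f)\bullet D^2f$. So $\partial_tf<G$ on a small compact cylinder $K$ around $X_0$ whenever $T(\nu,\nabla f)$ is small. For the remaining $\nu$, the quantity $\lambda^2T(\nu,\nabla f)$ is bounded away from zero. Hence there is $\gamma>0$ such that
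\begin{equation}\label{absorb}
s\,(\partial_tf-G)\le\lambda^2T(\nu,\nabla f)\qquad\text{on $K$, for all $\nu$ and $0\le s\le2\gamma$.}
\end{equation}
We decrease $\gamma$ so that $f<-\gamma$ at those points of $M\cap\{t\le t_0\}$ which lie on the parabolic boundary of $K$. Since $M$ is closed, this remains true on $M\cap\{t\le t_1\}$ for some $t_1>t_0$, and we may also arrange that $f\le\gamma$ on $M\cap K\cap\{t\le t_1\}$. If $t_0=\max J$, we take $t_1=t_0$.

Let $F=\max\{f+\gamma,0\}$. For $t\le t_1$ we may use $\varphi=F^4$ in \eqref{brakke} and $g=4F^3Y$ in condition 1, after multiplying by a cutoff function which does not alter them near $M\cap K$. Let $\alpha$, $\beta$ and $T$ be taken with $\nu'=\nabla f$. Then $\xi\bullet\nabla f=\lambda\alpha$, $p\bullet Y=\lambda\beta$ and $Y\bullet\nabla f=\lambda^2$, so condition 1 reads
\[
\int4F^3\lambda\beta H\,d\mu_t=-\int\big(12F^2\lambda^2T+4F^3G\big)\,d\mu_t .
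\]
The inner integral in \eqref{brakke} therefore equals
\[
\int\Big(4F^3(\partial_tf-G)-F^4H^2+4F^3\lambda(\alpha-\beta)H-12F^2\lambda^2T\Big)\,d\mu_t .
\]
The two middle terms add up to at most $4F^2\lambda^2(\alpha-\beta)^2$, which is at most $8F^2\lambda^2T$ by \eqref{tilt}. So the integrand is at most $4F^2\big(F(\partial_tf-G)-\lambda^2T\big)$, and this is nonpositive on $M\cap K$ by \eqref{absorb}. As $\varphi$ vanishes at the initial time of $K$, we get $\int\varphi\,d\mu_t=0$ for all $t\le t_1$. This is impossible, since $\varphi(X_0)>0$ and $X_0\in M$.
\end{proof}

For $q\in e^\perp$ let $a^e(q)$ be the restriction of $\phi(e-q)D^2\phi(e-q)$ to $e^\perp$. It is positive definite, and the flow of a graph is described by the equation $u_t=a^e(Du)\bullet D^2u$.

\begin{Lemma}\label{flatlimit}
Suppose $0<\delta<1$, $(\mu^j_t)$ are $\phi$-Brakke flows in $Q_1$, the unit vectors $e_j$ converge to $e$, and
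\[
\mu^j(Q_1)\le(2-\delta)\phi(e_j)\omega_n,\qquad\sup_{M^j}|x\bullet e_j|\to0 .
\]
Then every compact $K\subseteq B_1\times(-\delta/2,0]$ satisfies
\[
\limsup_{j\to\infty}m^j(K)=\limsup_{j\to\infty}\frac{\mu^j(K)}{\phi(e)}\le\int\Haus n(K_t\cap e^\perp)\,dt .
\]
\end{Lemma}

\begin{proof}
By \eqref{energy}, the measures $\mu_t^j$ and $H^2\mu^j$ are uniformly bounded on compact subsets of $Q_1$. By \eqref{cacc}, $T(\nu,e_j)\mu^j\to0$ locally. This proves the equality. For the inequality we may pass to subsequences.

For $0\le\varphi\in C^1_c(B_1)$ the function
\begin{equation}\label{monotone}
t\mapsto\int\varphi\,d\mu^j_t-\int^t\!\!\int H\,\xi\bullet\nabla\varphi\,d\mu^j_s\,ds
\end{equation}
is nonincreasing. By Helly's theorem we may therefore assume that $\mu_t^j$ converges to a measure $\mu_t$ for every $t$. By Fatou's lemma, for a.e.\ $t$ there is a further subsequence along which $H^2\mu^j_t$ is locally bounded. Along it, \eqref{cacc} shows that $V_t^j$ converges to the varifold with weight $\mu_t/\phi(e)$ and constant tangent plane $e^\perp$, and this varifold is supported in $e^\perp$. If $g$ has values in $e^\perp$, then $\int H\,p\bullet g\,d\mu^j_t\to0$, so $\int\Div g\,d\mu_t=0$. Hence $\mu_t=\theta(t)\phi(e)\Haus n\llcorner e^\perp$ for a constant $\theta(t)$, which is an integer by \ref{integrality}.

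Choose $\varphi$ with $\varphi(0)>0$ and $\nabla\phi(e)\bullet\nabla\varphi=0$ on $e^\perp$. Then the double integral in \eqref{monotone} tends to zero, so $\theta$ is nonincreasing. Since $\int_{-1}^0\theta\le2-\delta$, we conclude that $\theta\le1$ a.e.\ in $(-\delta/2,0]$. Fatou's lemma now gives the inequality.
\end{proof}

\section{A sufficient condition for closed sets to converge to a caloric graph}

No varifolds appear in this section. We fix a connected open set $\Omega\subseteq\R^n$ and $t_*<0$, we put $W=\Omega\times(t_*,0]$, and we write $|\cdot|$ for $\Leb{n+1}$.

\begin{Definition}\label{condition}
Let $A$ be a relatively closed subset of $W\times[-1,1]$, and let $a$ map $\R^n$ into the symmetric matrices. We say that $A$ satisfies the \emph{barrier condition with coefficients $a$} if the following holds for both choices of sign. Whenever $\psi(y,t)$ is smooth and the restriction of $\pm(z-\psi(y,t))$ to $A\cap\{t\le t_0\}$ has a local maximum at $(y_0,t_0,z_0)\in A$, then
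\[
\pm\big(\psi_t-a(D\psi)\bullet D^2\psi\big)\le0\qquad\text{at $(y_0,t_0)$.}
\]
\end{Definition}

\begin{Lemma}[Main Lemma]\label{abp}
Suppose $\kappa>0$, $0<\eta<1$, $B$ is a closed ball, and the concentric closed ball $B'$ whose radius is larger by $(6/\kappa)^{1/2}$ lies in $\Omega$. Suppose $A$ satisfies the barrier condition with coefficients $a$, where
\[
(1-\eta)I\le a(q)\le(1+\eta)I\qquad\text{for $|q|\le(6\kappa)^{1/2}$.}
\]
For $y\in B$ and $t_*<t\le0$ let
\[
w(y,t)=\sup\big\{z-\tfrac\kappa2|y'-y|^2:(y',t,z)\in A\big\}.
\]
Then the following two statements hold.
\begin{enumerate}
\item[(1)] The function $\max\{w(y,t),-2\}-2n\kappa t$ is nonincreasing in $t$.
\item[(2)] Suppose $R=B\times[t_1,t_2]\subseteq W$, $w>-2$ on $R$, and $\ell\in\R$. Put
\[
E=R\cap\{w>\ell\},\qquad\Gamma=A\cap\big(B'\times[t_1,t_2]\times(\ell,1]\big).
\]
Then
\[
|\pi(\Gamma)|\ge b^n\,\frac{|E|^{n+1}}{|R|^n},\qquad\text{where}\quad b=\frac{1-\eta}{1+\eta+3/(n\kappa(t_2-t_1))}.
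\]
\end{enumerate}
\end{Lemma}

\begin{proof}
A point of $A$ with $z-\frac\kappa2|y'-y|^2>-2$ has $|y'-y|^2<6/\kappa$. In particular the supremum is attained, with $y'\in B'$, wherever $w>-2$.

To prove (1), fix $y$, $s$ and $d>\max\{w(y,s),-2\}$, and let
\[
\psi(y',t)=d+\tfrac\kappa2|y'-y|^2+2n\kappa(t-s).
\]
The set of points of $A$ with $t\ge s$ and $z\ge\psi$ is compact. If it is nonempty, its earliest time exceeds $s$. At that time we apply the barrier condition at a maximum point of $z-\psi$ and obtain $2n\kappa\le n\kappa(1+\eta)$, which is false. So the set is empty, and (1) follows.

To prove (2), consider on $R$ the function
\[
v(y,t)=\tfrac12|y|^2+w(y,t)/\kappa=\max\big\{y\bullet y'-\tfrac12|y'|^2+z/\kappa:(y',t,z)\in A\big\}.
\]
It is convex in $y$, and $v-2nt$ is nonincreasing in $t$. So \eqref{krylov} holds almost everywhere in $R$. Fix an interior point $(y,t)$ at which it holds, and put $S=D^2v(y,t)\ge0$. The maximum is attained at a contact point $(y',t,z')\in A$ with $y'=Dv(y,t)$.

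We first bound the trace at this contact point. If $(y'+k,t+s,z)\in A$, then for every small $h$
\[
z/\kappa\le v(y+h,t+s)-(y+h)\bullet(y'+k)+\tfrac12|y'+k|^2 .
\]
Let $\lambda>0$, $L=(S+\lambda I)^{-1}$ and $h=Lk$. Using \eqref{krylov} and $LSL\le L$, we get
\[
(z-z')/\kappa\le(y'-y)\bullet k+\tfrac12(I-L)k\bullet k+v_t\,s+o(|k|^2+|s|).
\]
Therefore the barrier condition applies at the contact point to
\[
\psi(y'+k,t+s)=\kappa\Big[(y'-y)\bullet k+\tfrac12\big((1+\lambda)I-L\big)k\bullet k+(v_t-\lambda)s\Big].
\]
It gives $(1-\eta)\trace L\le n(1+\eta)(1+\lambda)+\lambda-v_t$. Letting $\lambda\to0$, we see that $S$ is invertible and
\begin{equation}\label{trace}
(1-\eta)\trace S^{-1}\le n(1+\eta)-v_t .
\end{equation}
Since $v-2nt$ is nonincreasing and $-2<w\le1$,
\[
\int_{t_1}^{t_2}v_t\,dt\ge v(y,t_2)-v(y,t_1)\ge-3/\kappa .
\]
Integrating \eqref{trace} over $R$, we conclude that
\begin{equation}\label{traceint}
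\int_R\trace S^{-1}\le n|R|/b .
\end{equation}

Now fix $t$, and let $E'_t$ be the set of those $y$ with $(y,t)\in E$ to which the preceding argument applies. The map $Dv(\cdot,t)$ is injective on $E_t'$. Indeed, a convex function with the same gradient at two points is affine between them, whereas $S$ is invertible. This map has relative differential $S$ at each point of $E'_t$. Its image lies in $\pi(\Gamma)_t$, because $z'\ge w(y,t)>\ell$. We apply in turn the area formula \cite[3.1.8, 3.2.3]{Fe} with Fubini's theorem, the inequality between the arithmetic and geometric means, and Jensen's inequality. For $|E|>0$ this gives
\[
|\pi(\Gamma)|\ge\int_E\det S\ge\int_E\Big(\frac{n}{\trace S^{-1}}\Big)^n\ge|E|\Big(\frac{n|E|}{\int_E\trace S^{-1}}\Big)^n .
\]
Together with \eqref{traceint}, this proves (2).
\end{proof}

Below, closed sets converge in the sense of Kuratowski, relative to $W\times[-1,1]$. Every sequence has a convergent subsequence.

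\begin{Theorem}\label{criterion}
Suppose $A_j\to A$, the set $A$ contains a point with $t=0$, and the following three conditions hold.
\begin{enumerate}
\item[(I)] $A_j$ satisfies the barrier condition with coefficients $a_j$, and $a_j$ converges locally uniformly to a constant positive definite matrix $a_\infty$.
\item[(II)] $A_j$ and a measure $m_j$ satisfy the Lusin (N) condition with unit density.
\item[(III)] There is $\theta<2$ such that $\limsup_jm_j(K\times[-1,1])\le\theta|K|$ for all compact $K\subseteq W$.
\end{enumerate}
Then $A$ is the graph of a continuous function $u:W\to[-1,1]$ which solves $u_t=a_\infty\bullet D^2u$ in the interior of $W$.
\end{Theorem}

\begin{proof}
After a linear change of the variable $y$, and multiplication of $m_j$ by its Jacobian, we may assume $a_\infty=I$. On $\Omega\times(t_*,\infty)$ define
\[
u^+(y,t)=\sup\{z:(y,t,z)\in A\},\qquad u^-(y,t)=\inf\{z:(y,t,z)\in A\},
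\]
with $\sup\varnothing=-\infty$ and $\inf\varnothing=\infty$. A strict local maximum of $z-\psi$ on $A$ is a limit of local maxima on $A_j$. By (I), the upper semicontinuous function $u^+$ is thus a viscosity subsolution of the heat equation, and so is $-u^-$. Their truncations from below are subtemperatures, see \ref{facts}.

The characteristic function of $\pi(A)$ is the decreasing limit of the subtemperatures $\max\{0,1+\lambda(u^++1)\}$ as $\lambda\downarrow0$. It equals $1$ at some point with $t=0$. As $\pi(A)$ is relatively closed, the strong maximum principle gives $\pi(A)=W$. So $-1\le u^-\le u^+\le1$ on $W$.

We claim that $u^+=u^-$ almost everywhere in $W$. Otherwise there are $\ell\in\R$ and $\gamma>0$ such that
\[
F=W\cap\{u^+>\ell+\gamma\}\cap\{u^-<\ell-\gamma\}
\]
has positive measure. Let $0<\sigma<1$. Near a density point of $F$ we choose a compact cylinder $R=B\times[t_1,t_2]\subseteq W$ with $t_2<0$ and $|F\cap R|\ge(1-\sigma)|R|$. Fix $\kappa$ so large that the ball $B'$ of \ref{abp} lies in $\Omega$. For large $j$, Lemma \ref{abp} applies to $A_j$ with $\eta=\eta_j\to0$. Let $w_j$ be the corresponding function.

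Suppose $(y_j,s_j)\in R$ converges to $(y,t)$, and let $t<t'<0$. The point $(y,t',u^+(y,t'))$ is a limit of points of $A_j$. Hence \ref{abp}(1) yields
\begin{equation}\label{lower}
\liminf_{j\to\infty}\max\{w_j(y_j,s_j),-2\}\ge u^+(y,t')-2n\kappa(t'-t).
\end{equation}
We let $t'\downarrow t$ in two ways. First, using only $u^+\ge-1$ and the compactness of $R$, we find that $w_j>-2$ on $R$ for large $j$. Second, for almost every $(y,t)\in F\cap R$ we can let $t'\downarrow t$ with $(y,t')\in F$, and we obtain $\liminf_jw_j(y,t)>\ell$. Consequently
\[
\liminf_{j\to\infty}|R\cap\{w_j>\ell\}|\ge(1-\sigma)|R| .
\]
Put $R'=B'\times[t_1,t_2]$. From \ref{abp}(2) and (II) we infer that
\[
\liminf_{j\to\infty}m_j\big(R'\times(\ell,1]\big)\ge\Big(1+\frac{3}{n\kappa(t_2-t_1)}\Big)^{-n}(1-\sigma)^{n+1}|R| .
\]
Replacing $z$ by $-z$, we get the same bound for $R'\times[-1,\ell)$. These two sets are disjoint, so (III) gives
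\[
2\Big(1+\frac{3}{n\kappa(t_2-t_1)}\Big)^{-n}(1-\sigma)^{n+1}|R|\le\theta|R'| .
\]
Letting $\kappa\to\infty$ we find $2(1-\sigma)^{n+1}\le\theta$, which is false for small $\sigma$. This proves the claim.

Finally let $X\in W$. By the claim, $u^+$ and $u^-$ have the same mean over each small heat ball centred at $X$. This mean is at least $u^+(X)$ and at most $u^-(X)$. Hence $u^+=u^-$ everywhere in $W$, and this function is continuous and has the mean value property.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{partial}}

Fix $0<\delta<1$. Constants may now depend also on $\delta$. We say that a flow is \emph{$\eps$-flat at $(X,r)$ in direction $e$} if $X=(x,t)\in M$, the flow is defined in $Q_r(X)$, and
\begin{gather*}
\mu(Q_r(X))\le(2-\delta)\phi(e)\omega_nr^{n+2},\\
|(x'-x)\bullet e|\le\eps r\qquad\text{for $(x',t')\in M\cap Q_r(X)$.}
\end{gather*}

\begin{Lemma}\label{blowup}
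Suppose $(\mu^j_t)$ is $\eps_j$-flat at $((0,0),1)$ in direction $e_j$, with $0<\eps_j\to0$ and $e_j\to e$. Identify the planes $e_j^\perp$ with $\R^n$ by a convergent sequence of isometries, and let $W=\{|y|<1/2\}\times(-\delta/2,0]$. Then a subsequence of the sets
\[
A_j=\{(y,t,z/\eps_j):(y,t)\in W,\ (y+ze_j,t)\in M^j\cap Q_1\}
\]
converges to the graph of a continuous function $u:W\to[-1,1]$ with $u(0,0)=0$ and $u_t=a^e(0)\bullet D^2u$.
\end{Lemma}

\begin{proof}
Each $A_j$ contains the origin. Let $m_j$ be the image of $m^j$ under the stretching that defines $A_j$. We check the hypotheses of \ref{criterion}.
\begin{enumerate}
\item[(I)] \emph{$A_j$ satisfies the barrier condition with $a_j(q)=a^{e_j}(\eps_jq)$.} Apply \ref{barrier} to $f=\pm(z-\eps_j\psi)$ and recall that $\phi$ is even. Clearly $a_j\to a^e(0)$ locally uniformly.
\item[(II)] \emph{$A_j$ and $m_j$ satisfy the Lusin (N) condition with unit density.} This is \ref{lusinflow}, since the stretching does not affect $\pi$.
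\item[(III)] \emph{The mass bound holds with $\theta=1$.} This follows from \ref{flatlimit}. \qedhere
\end{enumerate}
\end{proof}

\begin{Lemma}\label{improve}
There exist $0<\tau\le\sqrt\delta/4$, $\eps_0>0$ and $C<\infty$ with the following property. If a flow is $\eps$-flat at $(X,r)$ in direction $e$ and $0<\eps\le\eps_0$, then
\begin{enumerate}
\item[(1)] it is $\tau^{1/2}\eps$-flat at $(X,\tau r)$ in a direction $e'$ with $|e'-e|\le C\eps$;
\item[(2)] it is $(2\eps/\tau)$-flat at $(X',\tau r)$ in direction $e$ for every $X'\in M\cap Q_{\tau r}(X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The matrices $a^e(0)$ are bounded and positive definite uniformly in $e$. By interior estimates there is $C_0$ such that every function $u$ as in \ref{blowup} satisfies $|Du(0,0)|\le C_0$ and
\[
|u(y,t)-Du(0,0)\bullet y|\le C_0s^2\qquad\text{for $|y|\le s$, $-s^2\le t\le0$, $s\le\sqrt\delta/4$.}
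\]
Choose $\tau\le\sqrt\delta/4$ with $2C_0\tau^{1/2}\le1$, and let $C=2C_0$.

If no $\eps_0$ worked, we would have counterexamples with $X=(0,0)$, $r=1$, $\eps_j\to0$ and $e_j\to e$. Pass to the subsequence of \ref{blowup}, and let $e_j'$ be the unit vector in the direction of $e_j-\eps_jDu(0,0)$. For large $j$ we have $|e_j'-e_j|\le C\eps_j$ and
\[
|x\bullet e_j'|\le\eps_j\big(C_0\tau^2+o(1)\big)\le\tau^{3/2}\eps_j\qquad\text{on $M^j\cap Q_\tau$.}
\]
The height bound in (2) is immediate. Finally, \ref{flatlimit} gives
\[
\limsup_{j\to\infty}\mu^j(Q_\tau(X_j))\le\phi(e)\omega_n\tau^{n+2}
\]
for every sequence $X_j\in Q_\tau$. As $2-\delta>1$, the mass bounds in (1) and (2) hold for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s>0$ be small. If $X=(x,t)\in M\cap Q_{1-s}$ and $|x\bullet e|>2s$, then \ref{density} applied to $Q_s(X)$ gives $\int_{Q_1}(x\bullet e)^2d\mu\ge cs^{n+4}$. So if $\eps$ is small enough, then $|x\bullet e|\le2s$ on $M\cap Q_{1-s}$. After a dilation, and with $\delta/2$ in place of $\delta$, we may therefore assume that the flow is $\eps$-flat at $((0,0),1)$ in direction $e$, with $\eps$ as small as we please.

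\emph{Decay.} Let $X=(x,t)\in M\cap Q_\tau$. We apply \ref{improve}(2) once and then \ref{improve}(1) repeatedly. For each $i\ge1$ the flow is $C\eps\tau^{i/2}$-flat at $(X,\tau^i)$ in some direction $e_i$. These directions converge to a vector $e_X$, with $|e_i-e_X|\le C\eps\tau^{i/2}$ and $|e_X-e|\le C\eps$. Hence
\begin{equation}\label{decay}
|(x'-x)\bullet e_X|\le C\eps\,r^{3/2}\qquad\text{for $(x',t')\in M\cap Q_r(X)$ and $r\le\tau$.}
\end{equation}
In particular $\pi$ is injective on $M\cap Q_\tau$. Let $G$ be the image under $\pi$ of $M\cap\{|y|\le\tau/2,\ t>-\tau^2\}$. It is relatively closed in $\R^n\times(-\tau^2,0]$.

\emph{There are no holes.} Suppose $(y_0,t_0)\notin G$, where $|y_0|<\tau/8$ and $-\tau^2<t_0<0$. Choose $0<r_0<\tau/4$ such that $G$ does not meet $\{|y-y_0|\le r_0\}\times\{t_0\}$. Let $\varrho$ be the affine function with $\varrho(t_0)=r_0$ and $\varrho(0)=\tau/4$, and put
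\[
N=\{(y,t):t_0\le t\le0,\ |y-y_0|\le\varrho(t)\}.
\]
Since $(0,0)\in N\cap G$, there is an earliest point $(y_1,t_1)$ of $N\cap G$, and $t_1>t_0$. Let $X_1\in M$ lie above it. Choose $v\in\R^n$ with $|v|=1/4$, pointing from $y_1$ towards $y_0$ if these points differ. For all $(v',s')$ in a fixed neighbourhood of $(v,-\delta/4)$ and all small $r>0$, the point $(y_1+rv',t_1+r^2s')$ belongs to $N\cap\{t<t_1\}$, and hence not to $G$.

On the other hand, \ref{blowup} applies to the dilations of the flow by $\tau^{-i}$ about $X_1$. It shows that their supports accumulate at every point of $(e_{X_1}^\perp\cap B_{1/2})\times(-\delta/2,0]$. One of these points projects to $(v,-\delta/4)$, a contradiction. Since $G$ is closed, it contains $P=\{|y|<\tau/8\}\times(-\tau^2,0]$.

\emph{Smoothness.} Over $P$ the support is thus the graph of a function $u$ with $|u|\le\eps$. By \eqref{decay}, for each $(y,t)\in P$ there is a vector $q$ with $|q|\le C\eps$ such that
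\[
|u(y',t')-u(y,t)-q\bullet(y'-y)|\le C\eps\big(|y'-y|+|t'-t|^{1/2}\big)^{3/2}
\]
whenever $(y',t')\in P$ and $t'\le t$. So $q=Du(y,t)$. Comparing two such expansions on the earlier of their two time slices, we see that $u$ and $Du$ are H\"older continuous, with uniform bounds on smaller cylinders. By \ref{barrier}, $u$ is a viscosity solution of the linear equation with the H\"older coefficients $a^e(Du(y,t))$. On a smaller cylinder this equation has a classical solution with the boundary values of $u$, and by comparison that solution is $u$. Schauder's estimates \cite{Li} now bound all derivatives of $u$ up to $t=0$.

\emph{Multiplicity.} For a.e.\ $t$, the varifold $V_t$ is carried by the graph and has an integer multiplicity there. This multiplicity is positive almost everywhere by \ref{lusinflow}. It is at most $2-\delta$ almost everywhere, by Lebesgue's differentiation theorem and the mass bounds at $(X,\tau^i)$, since $e_X$ is the normal at $X$. So it equals one for a.e.\ $t$. A monotone function that agrees almost everywhere with a continuous function agrees with it at all interior points. Applying this to \eqref{monotone} extends the conclusion to every $t<0$.
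\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
By \eqref{brakke}, the distribution
\[
\mathscr D(\varphi)=\int(\partial_t\varphi+H\,\xi\bullet\nabla\varphi)\,d\mu
\]
is a Radon measure over $U\times J$, and $\mathscr D\ge H^2\mu$. For $0\le\varphi\in C^1_c(U)$, the decrease of the monotone function \eqref{monotone} between $t_1$ and $t_2$ is at most $\int_{U\times[t_1,t_2]}\varphi\,d\mathscr D$.

Fix $t$ such that $\mu_t=\phi(\nu)\|V_t\|$ with $V_t$ integral and $\mathscr D(U\times\{t\})=0$. Almost every $t$ is of this kind. Then $\Haus n$ a.e.\ $x\in U$ has two properties. First, $V_t$ has a tangent plane $e^\perp$ at $x$ with integer multiplicity $\theta=\Theta^n(\|V_t\|,x)\ge0$, where $e$ is arbitrary if $\theta=0$. Second,
\begin{equation}\label{defect}
r^{-n}\mathscr D\big(B_r(x)\times[t-r^2,t+r^2]\big)\to0\qquad\text{as $r\to0$.}
\end{equation}
To see \eqref{defect}, let $U'\Subset U$ be open. By the $5r$ covering lemma, the set of $x\in U'$ at which the upper limit exceeds $\lambda>0$ has $\Haus n$ measure at most $C\lambda^{-1}\mathscr D(U'\times[t-h,t+h])$ for every small $h>0$. This tends to $0$ with $h$.

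Fix such an $x$. Let $(\mu^r_s)$ be the flow dilated by $1/r$ about $(x,t)$, and let $\mathscr D^r$ be the corresponding measure. By \eqref{defect}, $\mathscr D^r\to0$ locally. Let $\zeta\in C^1_c(\R^{n+1})$ and $d_r=\mathscr D^r(\spt\zeta\times[-2,2])$. The Cauchy--Schwarz inequality gives
\[
\sup_{|s|\le2}\Big|\int\zeta^2d\mu^r_s-\int\zeta^2d\mu^r_0\Big|\le C_\zeta\,d_r+C_\zeta\,d_r^{1/2}\Big(\sup_{|s|\le2}\int\zeta^2d\mu^r_s\Big)^{1/2}.
\]
It follows that the supremum on the right stays bounded, and then that the left side tends to zero. Thus $\mu^r_s\to\theta\phi(e)\Haus n\llcorner e^\perp$ uniformly for $|s|\le2$.

If $\theta=0$, then $(x,t)\notin M$ by \ref{density}. If $\theta=1$, let $\rho\le1$ be given by \ref{main} for $\delta=1/2$. The supports of the dilated flows contain points $X_r$ converging to $(0,\rho^2/2)$. For small $r$ the hypotheses of \ref{main} hold in $Q_1(X_r)$, and $Q_\rho(X_r)$ contains the origin in its interior. Hence $(x,t)$ is regular.
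\end{proof}

\end{document}
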